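\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Hm}{\mathcal{H}_{\mathrm{m}}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tmu}{\tilde{\mu}}
\newcommand{\aff}[6]{\left(\begin{array}{cc|c}#1&#2&#3\\#4&#5&#6\end{array}\right)}

\title[Weak measure classification in rank one]{Horocycle dynamics in rank one
invariant subvarieties: an elementary proof of the weak measure classification}
\author{Claude}
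\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chaika, Weiss and Ygouf proved that on an invariant subvariety of rank one and
Rel-dimension one, a saddle connection free ergodic measure for the horocycle
flow is a real Rel push of the natural measure on an invariant subvariety. We
give a short proof which uses neither the Eskin--Mirzakhani theorem nor the
classification of horospherical measures. The only results it quotes about
translation surfaces, beyond their basic structure, are the nondivergence of the
horocycle flow and the existence of the real Rel flow. The proof applies without
change in every Rel-dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The group $G \df \mathrm{SL}_2(\R)$ acts on each stratum $\HH$ of translation
surfaces. Write
\[
u_s \df \begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
g_t \df \begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
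u^-_r \df \begin{pmatrix}1&0\\r&1\end{pmatrix}.
\]
The subgroups $U\df\{u_s\}$ and $A\df\{g_t\}$ give the {\em horocycle flow} and
the {\em geodesic flow}. An invariant subvariety $\N$ carries a natural
probability measure $m_\N$, and the images of $m_\N$ under real Rel are ergodic
$U$-invariant measures. In the terminology of Chaika, Weiss and Ygouf
\cite{CWY}, an invariant subvariety $\M$ satisfies the {\em weak classification
of $U$-invariant measures} if these images, for $\N\subset\M$, are the only
ergodic $U$-invariant probability measures on $\M$ for which almost no surface
has a horizontal saddle connection. Their main theorem \cite[Thm.~3.3]{CWY}
establishes this when $\M$ has rank one and Rel-dimension one, and a further
argument allows marked points to be added \cite[Cor.~4.5]{CWY}.

This paper gives a simpler proof of both results. The Rel-dimension plays no
role in it, so Theorem \ref{thm: main} gives the weak classification for {\em
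every} invariant subvariety of rank one. This case was left open in \cite{CWY}.

The proof in \cite{CWY} starts with a drift argument and with results of
\cite{BSW} on generic points and stabilizers of measures. It then splits into
two cases. One is settled by the theorem of Eskin and Mirzakhani \cite{EM}, and
the other by the classification of horospherical measures \cite{SSWY}. Marked
points require a disintegration and two more drift arguments. We keep only the
first drift argument, which we prove from scratch. The two results we quote,
Propositions \ref{prop: real rel} and \ref{prop: nondivergence}, also underlie
the proof in \cite{CWY} (the second one through \cite{SSWY}).

Here is an outline. Let $\mu$ be the measure, and let $W$ be the space of real
Rel directions which preserve it. We do not try to enlarge $W$. Instead we read
the drift argument as a constraint: transversally to the orbits of $AU$ and real
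Rel, a set of uniformly generic points lies on a Lipschitz graph over
$\R\times W$ (Corollary \ref{cor: graph}). Counting disjoint translates of a box
shows that the projection of $\mu$ to $\R\times W$ is absolutely continuous
(Proposition \ref{prop: ac}). The rest follows from three properties of Lebesgue
measure.
\begin{itemize}
\item Fubini's theorem provides pairs of points which drift in the geodesic
direction, so a real Rel push of $\mu$ is $A$-invariant.
\item Continuity of translations in $L^1$ shows that this push is $G$-invariant.
\item A family of essentially disjoint sets of positive measure is countable,
which forces the push to charge a single linear manifold.
\end{itemize}
A reader who is willing to quote \cite{EM}, as \cite{CWY} does, can stop after
the first of these steps.

The drift argument is due to Ratner \cite{Ra1,Ra2}. It was adapted to
translation surfaces by Eskin, Marklof and Morris \cite{EMM}, and then in
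\cite{CW,BSW,CWY}; Proposition \ref{prop: drift} is a version of
\cite[Prop.~3.1]{CWY} which records the direction of the drift. Playing the
absence of extra invariance against a count of boxes goes back to Ratner's
covering argument \cite{Ra1} and to the entropy argument of Margulis and Tomanov
\cite{MT}. Propositions \ref{prop: ac} and \ref{prop: G} can be viewed as an
elementary substitute for the latter, made possible by the Lipschitz graph. The
homogeneous counterpart of Proposition \ref{prop: linear} has a short proof by a
different method \cite{Ein}. Recently Solan \cite{So} announced a description of
the limits of $g_{t*}\mu$ as $t\to\pm\infty$, in any rank. His outline also
combines drift with a bound on the measure of boxes. It iterates the drift along
larger and larger foliations and relies on \cite{EM}. We do not use it.

\section{Strata of translation surfaces}\label{sec: prelims}

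We follow the conventions of \cite[\S2]{CWY}, where more background can be
found. All surfaces have area one.

\subsection{Period coordinates and invariant subvarieties}

Let $S$ be the model surface and $\Sigma\subset S$ the set of labeled
singularities. Marked points are allowed, and count as endpoints of saddle
connections. The group $\Gamma\df\mathrm{Mod}(S,\Sigma)$ acts properly
discontinuously on the marked stratum $\Hm$, with quotient map $\pi:\Hm\to\HH$.
We regard functions on $\HH$ as functions on $\Hm$. The horizontal and vertical
periods define a local diffeomorphism
\[
\dev:\Hm\to\{(X,Y)\in H^1(S,\Sigma;\R)^2:\langle X,Y\rangle=1\},\qquad
\dev(q)=(X_q,Y_q),
\]
where $\langle\cdot,\cdot\rangle$ is the intersection form. The radical of this
form is $Z\df\ker\big(H^1(S,\Sigma;\R)\to H^1(S;\R)\big)$, and $\Gamma$ acts
trivially on $Z$.

A probability measure $\nu$ on $\HH$ lifts to the $\Gamma$-invariant Radon
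measure
$\tilde\nu(D)\df\int\#\{\gamma\in\Gamma:\gamma\tilde q\in D\}\,d\nu(q)$ on
$\Hm$, where $\tilde q$ is any preimage of $q$. By proper discontinuity, for
each compact $D\subset\Hm$ there is a constant $C_D$ such that
\begin{equation}\label{eq: lift}
\pi_*(\tilde\nu|_D)\le C_D\,\nu\qquad\text{for all }\nu.
\end{equation}

A {\em linear manifold modeled on} a subspace $V\subset H^1(S,\Sigma;\R)$ is a
connected component $\LL$ of $\dev^{-1}(V^2)$. Its image $\M=\pi(\LL)$ is an
{\em invariant subvariety} if the $\Gamma$-translates of $\LL$ form a locally
finite family and the stabilizer of $\LL$ acts on $V$ with determinant one.
Lebesgue measure on $V^2$ induces a measure on $\LL$ by the cone construction,
and $m_\M$ is the probability measure whose lift is proportional to the sum of
the corresponding measures on the translates of $\LL$. Put $Z_\M\df V\cap Z$.
The {\em Rel-dimension} of $\M$ is $\dim Z_\M$, and $\M$ has {\em rank one} if
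$\dim V/Z_\M=2$.

\subsection{Rel and displacements}

For $v=(x,y)\in Z^2$, let $\Rel_v$ be the time-one map of the vector field which
equals $v$ in period coordinates. We abbreviate $\Rel_{(x,0)}$ to $\Rel_x$; this
is {\em real Rel}. For $\ell=(g,v)\in G\ltimes Z^2$ put
$\ell\cdot q\df\Rel_v(gq)$. The map $(\ell,q)\mapsto\ell\cdot q$ is defined and
continuous on an open set. It commutes with $\Gamma$, so it makes sense on both
$\Hm$ and $\HH$. We write
\[
\ell=\aff abxcdy,\quad\text{so that}\quad
\dev(\ell\cdot q)=(aX_q+bY_q+x,\ cX_q+dY_q+y).
\]
This is not a group action. However, $h\in G$ maps the vector field $v$ to the
vector field $hv$, and therefore
\begin{equation}\label{eq: equivariance}
h(\ell\cdot q)=(h\,\ell\,h'^{-1})\cdot(h'q)\qquad\text{for }h,h'\in G,
\end{equation}
each side being defined when the other one is.

Suppose $\M=\pi(\LL)$ has rank one. Then $V=\R X_q\oplus\R Y_q\oplus Z_\M$ for
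every $q\in\LL$. Hence for $q,q'\in\LL$ there is a unique element
$\ell(q,q')\in G\ltimes Z_\M^2$ which takes $\dev(q)$ to $\dev(q')$. We call it
the {\em displacement}. If $q$ and $q'$ are close enough to a given point $q_0$,
then $q'=\ell(q,q')\cdot q$, since both sides are close to $q_0$ and have the
same periods.

\subsection{Real Rel flow and nondivergence}

Let $\HH_\infty\subset\HH$ be the set of surfaces with no horizontal saddle
connection. A probability measure $\nu$ is {\em saddle connection free} if
$\nu(\HH_\infty)=1$. We use the following two results.

\begin{prop}[{\cite[\S11]{MW2}; see also \cite[\S\S4, 6]{BSW}}]
\label{prop: real rel}
For $z\in Z$ the map $\Rel_z$ is defined on all of $\HH_\infty$, and these maps
form an action of the group $Z$ on $\HH_\infty$ and on $\pi^{-1}(\HH_\infty)$.
\end{prop}

By \eqref{eq: equivariance} this action commutes with $U$, and
$g_t\Rel_z=\Rel_{e^tz}\,g_t$.

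\begin{prop}[{\cite[Thm.~6.3]{MW1}}]\label{prop: nondivergence}
For every $\varepsilon>0$ there is a compact $K\subset\HH$ such that
$\liminf_{T\to\infty}\frac1T\Leb\{s\in[0,T]:u_sq\in K\}\ge1-\varepsilon$ for all
$q\in\HH_\infty$.
\end{prop}

By Fatou's lemma, $\nu(K)\ge1-\varepsilon$ for every saddle connection free
$U$-invariant probability measure $\nu$.

\section{Horocycle dynamics in rank one invariant subvarieties}

{\em In this section $\M$ is an invariant subvariety of rank one, and $\mu$ is a
saddle connection free ergodic $U$-invariant probability measure on $\M$.} Let
\[
W\df\{z\in Z_\M:\Rel_{\tau z*}\mu=\mu\text{ for all }\tau\in\R\}.
\]
This is a linear subspace by Proposition \ref{prop: real rel}. Let
$k\df\dim W$, fix a Euclidean norm on $Z_\M$, and let $P:Z_\M\to W$ be the
orthogonal projection.

By the theorems of Birkhoff and Egorov there is a compact
$E\subset\M\cap\HH_\infty$ with $\mu(E)>0$ such that, for each $f\in C_c(\HH)$,
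\begin{equation}\label{eq: generic}
\frac1T\int_0^Tf(u_sq)\,ds\underset{T\to\infty}{\longrightarrow}\int f\,d\mu
\qquad\text{uniformly in }q\in E.
\end{equation}
Among the countably many translates which make up $\pi^{-1}(\M)$, choose a
linear manifold $\LL$ with $\tmu(\LL\cap\pi^{-1}E)>0$. Fix a point $q_0$ in the
support of the restriction of $\tmu$ to $\LL\cap\pi^{-1}E$. We denote by $Q$ the
intersection of $\LL\cap\pi^{-1}E$ with a small compact neighborhood of $q_0$.
We will shrink this neighborhood when convenient; we always have $\tmu(Q)>0$.

Let $(X_0,Y_0)\df\dev(q_0)$. The periods of $q\in\LL$ near $q_0$ can be written
uniquely as
\begin{equation}\label{eq: coordinates}
Y_q=\lambda(Y_0+\alpha X_0+\eta),\qquad X_q=\lambda^{-1}X_0+\beta Y_q+\xi,
\end{equation}
with $\lambda$ near $1$, and with $\alpha,\beta\in\R$ and $\eta,\xi\in Z_\M$
near $0$. Define
\[
\varphi:Q\to\R\times W,\qquad\varphi(q)\df(\alpha,P\eta).
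\]
For a second point $q'$ we use primed letters, and put
$\Delta\alpha\df\alpha'-\alpha$ and $\Delta\eta\df\eta'-\eta$. Substituting
$X_0=\lambda(X_q-\beta Y_q-\xi)$ into
$Y_{q'}/\lambda'=Y_q/\lambda+\Delta\alpha\,X_0+\Delta\eta$ shows that the
entries $c$ and $y$ of $\ell(q,q')$ are
\begin{equation}\label{eq: bottom row}
c=\lambda\lambda'\Delta\alpha,\qquad y=\lambda'\Delta\eta-c\,\xi.
\end{equation}

\subsection{The drift argument}

\begin{prop}\label{prop: drift}
Let $q_n,q_n'\in Q$ tend to $q_0$, with $(\Delta\alpha_n,\Delta\eta_n)\ne0$. Put
$T_n\df(|\Delta\alpha_n|+|\Delta\eta_n|)^{-1}$ and suppose that
$T_n(\Delta\alpha_n,\Delta\eta_n)\to(c,y)$. If $c=0$ then $y\in W$. If $c\ne0$
then $(\Rel_{y/c})_*\mu$ is $A$-invariant.
\end{prop}

\begin{proof}
Let $\ell_n\df\ell(q_n,q_n')$, with entries $a_n,b_n,c_n,d_n,x_n,y_n$. Then
$\ell_n$ tends to the identity, $T_n\to\infty$, $|c|\le1$, and
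$T_n(c_n,y_n)\to(c,y)$ by \eqref{eq: bottom row}. For
$\tau\in I\df[0,\frac12]$ put
\[
\psi_n(\tau)\df\frac{b_n/T_n+\tau d_n}{a_n+\tau T_nc_n},\qquad
\rho_n(\tau)\df u_{\tau T_n}\,\ell_n\,u_{-T_n\psi_n(\tau)}.
\]
By \eqref{eq: equivariance},
\begin{equation}\label{eq: drift}
u_{\tau T_n}q_n'=\rho_n(\tau)\cdot u_{T_n\psi_n(\tau)}q_n .
\end{equation}
We have $\psi_n(\tau)\to\tau/(1+\tau c)$ in $C^1(I)$, and
\[
\rho_n(\tau)=\aff{a_n+\tau T_nc_n}{0}{x_n+\tau T_ny_n}
{c_n}{(a_n+\tau T_nc_n)^{-1}}{y_n}
\]
converges uniformly on $I$ to the element $\rho(\tau)$ which acts as
$\Rel_{\tau y}\,g_{\log(1+\tau c)}$.

We claim that $\rho(\tau)$ preserves $\mu$. For $F\in C_c(I\times\HH)$, both
\begin{equation}\label{eq: two averages}
\int_IF(\tau,u_{\tau T_n}q_n')\,d\tau\qquad\text{and}\qquad
\int_IF(\tau,u_{T_n\psi_n(\tau)}q_n)\,d\tau
\end{equation}
tend to $\iint F\,d\mu\,d\tau$. Indeed, by \eqref{eq: generic} both orbits
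equidistribute over the times $[\sigma_1T_n,\sigma_2T_n]$, for any fixed
$0\le\sigma_1<\sigma_2$. It then suffices to substitute $\sigma=\psi_n(\tau)$ in
the second integral, and to approximate the dependence on the first variable by
step functions.

Let $O$ be the set of $p\in\HH$ such that $\rho(\tau)\cdot p$ is defined for all
$\tau\in I$. It is open and contains $\HH_\infty$. Let $F\ge0$, and let
$\chi\in C_c(O)$ satisfy $0\le\chi\le1$. The functions
$\chi(p)F(\tau,\rho_n(\tau)\cdot p)$, extended by zero, are defined for large
$n$ and converge uniformly to $\chi(p)F(\tau,\rho(\tau)\cdot p)$. So
\eqref{eq: drift} and \eqref{eq: two averages} give
\[
\iint F\,d\mu\,d\tau\ \ge\ \iint\chi(p)F(\tau,\rho(\tau)\cdot p)\,d\mu(p)\,d\tau.
\]
Letting $\chi$ increase to $\mathbf 1_O$, we see that $\Leb\times\mu$ dominates
its image under $(\tau,p)\mapsto(\tau,\rho(\tau)\cdot p)$. The two measures have
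the same mass, so they are equal. Thus $\rho(\tau)_*\mu=\mu$ for almost every
$\tau\in I$, and by dominated convergence for every $\tau\in I$.

If $c=0$ then $\rho(\tau)$ acts as $\Rel_{\tau y}$. If $c\neq0$ then it acts on
$\HH_\infty$ as $\Rel_{-y/c}\,g_{\log(1+\tau c)}\,\Rel_{y/c}$. Since an
interval generates the group $\R$, both assertions follow.
\end{proof}

\begin{cor}[Lipschitz graph]\label{cor: graph}
If $Q$ is small enough, there is $C>0$ such that
$|\Delta\eta|\le C|\varphi(q')-\varphi(q)|$ for all $q,q'\in Q$.
\end{cor}

\begin{proof}
Otherwise there are $q_n,q_n'\to q_0$ in $Q$ with
$|\Delta\eta_n|>n(|\Delta\alpha_n|+|P\Delta\eta_n|)$. Along a subsequence,
Proposition \ref{prop: drift} applies with $c=0$, $Py=0$ and $|y|=1$. It gives
$y\in W$, a contradiction.
\end{proof}

From now on $Q$ is so small that Corollary \ref{cor: graph} holds, that
$\frac12\le\lambda\le2$ on $Q$, and that the entries of $\ell(q,q')$ satisfy
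$\frac12\le a,d\le2$ and $|b|,|x|\le1$ for $q,q'\in Q$. After enlarging $C$, we
get from \eqref{eq: equivariance} and \eqref{eq: bottom row} that for all
$q,q'\in Q$,
\begin{equation}\label{eq: renormalize}
\begin{gathered}
g_{-t}q'=\aff{a}{e^{-2t}b}{e^{-t}x}{e^{2t}\lambda\lambda'\Delta\alpha}{d}{e^ty}
\cdot g_{-t}q,\\
\text{where }|y|\le C|\varphi(q')-\varphi(q)|.
\end{gathered}
\end{equation}

\subsection{Absolute continuity}

\begin{prop}\label{prop: ac}
The measure $\varphi_*(\tmu|_Q)$ is absolutely continuous with respect to
Lebesgue measure on $\R\times W$.
\end{prop}

\begin{proof}
The measures $\mu_t\df(g_{-t})_*\mu$ are saddle connection free, and invariant
under $U$ and under $\Rel_w$ for $w\in W$. Given $\varepsilon>0$, take $K$ from
Proposition \ref{prop: nondivergence} and put
$Q_t\df\{q\in Q:\pi(g_{-t}q)\in K\}$. Since $\mu_t(K)\ge1-\varepsilon$,
\eqref{eq: lift} gives $\tmu(Q\sm Q_t)\le C_Q\,\varepsilon$ for all $t$.

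Identify $W$ isometrically with $\R^k$. A {\em $t$-box} is a translate of
$[0,\delta e^{-2t}]\times[0,\delta e^{-t}]^k$ in $\R\times W$. We claim that
there are $\delta\in(0,1)$ and $C'>0$, depending on $K$, such that
\begin{equation}\label{eq: box}
\tmu(Q_t\cap\varphi^{-1}R)\le C'\,\Leb(R)
\qquad\text{for every $t$-box $R$ with }e^{-t}\le\delta.
\end{equation}
This implies the proposition. Indeed, a compact set $F$ of Lebesgue measure zero
can be covered by $t$-boxes whose total volume tends to $0$ as $t\to\infty$.
Hence $\tmu(\varphi^{-1}F)\le C_Q\,\varepsilon$, and $\varepsilon$ is arbitrary.

To prove \eqref{eq: box}, put $D\df g_{-t}(Q_t\cap\varphi^{-1}R)$. We have to
bound $\tmu_t(D)$, and may assume that $D$ contains a point $p$. By
\eqref{eq: renormalize}, every point of $D$ has the form
\[
\aff abxcdy\cdot p,\qquad
\begin{aligned}
&\tfrac12\le a,d\le2,\quad |c|,|y|=O(\delta),\\
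&|b|\le e^{-2t},\quad |x|\le e^{-t},
\end{aligned}
\]
where the implied constant depends only on $C$ and $k$. Consider the sets
\[
D_{s,w}\df u_s\Rel_w(D),\qquad
s\in[0,1]\cap5e^{-2t}\mathbb Z,\quad w\in[0,\delta]^k\cap3e^{-t}\mathbb Z^k.
\]
There are at least $\frac15(\delta/3)^ke^{(k+2)t}$ pairs $(s,w)$, and
$\tmu_t(D_{s,w})=\tmu_t(D)$ for each of them.

These sets are pairwise disjoint. Indeed, a point of $D_{s,w}$ has periods
\[
\big((a+sc)X_p+(b+sd)Y_p+x+w+sy,\ \ cX_p+dY_p+y\big).
\]
The second component determines $c$, $d$ and $y$. The first then determines
$b+sd$, and hence $s$, because $|b/d|\le2e^{-2t}$. Finally it determines $x+w$,
and hence $w$, because $|x|\le e^{-t}$.

Fix a compact $\tilde K\subset\Hm$ with $\pi(\tilde K)\supset K$, and take
$\gamma\in\Gamma$ with $\gamma p\in\tilde K$. The points of $\gamma D_{s,w}$ are
obtained from $\gamma p$ by applying a bounded element of $G$, two Rel maps of
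size $O(\delta)$, and $u_s$. So if $\delta$ is small enough in terms of
$\tilde K$, all the sets $\gamma D_{s,w}$ lie in one compact set $K'\subset\Hm$
which does not depend on $t$ or $R$. By \eqref{eq: lift},
\[
\tfrac15(\delta/3)^ke^{(k+2)t}\,\tmu_t(D)\le\tmu_t(K')\le C_{K'}.
\]
As $\Leb(R)=\delta^{k+1}e^{-(k+2)t}$, this proves \eqref{eq: box}.
\end{proof}

\begin{cor}\label{cor: A}
There is $z\in Z_\M$ such that $\Rel_{z*}\mu$ is $A$-invariant.
\end{cor}

\begin{proof}
However small $Q$ is, $\varphi(Q)$ has positive Lebesgue measure. By Fubini's
theorem it contains two distinct points with the same $W$-coordinate. Shrinking
$Q$, we obtain $q_n,q_n'\to q_0$ with $\Delta\alpha_n\ne0$ and
$P\Delta\eta_n=0$. Corollary \ref{cor: graph} gives
$|\Delta\eta_n|\le C|\Delta\alpha_n|$, so along a subsequence Proposition
\ref{prop: drift} applies with $c\ne0$.
\end{proof}

\subsection{From geodesic invariance to invariant subvarieties}

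\begin{prop}\label{prop: G}
If $\mu$ is $A$-invariant then it is $G$-invariant.
\end{prop}

\begin{proof}
We first note that for $f\in C_c(\HH)$,
\begin{equation}\label{eq: mixing}
\int_Qf(g_{-t}q)\,d\tmu(q)\underset{t\to\infty}{\longrightarrow}
\tmu(Q)\int f\,d\mu.
\end{equation}
This is Mautner's argument. Since $g_{-t}u_s=u_{se^{-2t}}g_{-t}$, every weak
limit point of $f\circ g_{-t}$ in $L^2(\mu)$ is $U$-invariant. It is therefore
constant, and by $A$-invariance the constant is $\int f\,d\mu$. Pairing with the
density of $\pi_*(\tmu|_Q)$, which is bounded by \eqref{eq: lift}, gives
\eqref{eq: mixing}.

Fix $r\in\R$, $f\in C_c(\HH)$ and $\varepsilon>0$. Since $f$ has compact
support, there is a neighborhood $\Omega$ of $u_r^-$ in $G\ltimes Z_\M^2$ such
that $|f(\ell\cdot p)-f(u^-_rp)|\le\varepsilon$ whenever $\ell\in\Omega$ and
$\ell\cdot p$ is defined. Put $\zeta_t\df(re^{-2t},0)\in\R\times W$. If
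$\varphi(q')=\varphi(q)+\zeta_t$, the displacement in \eqref{eq: renormalize} is
\[
\aff{a}{O(e^{-2t})}{O(e^{-t})}{\lambda\lambda'r}{d}{O(e^{-t})}.
\]
Shrink $Q$ so that $a,d,\lambda,\lambda'$ are close enough to $1$ for this
element to lie in $\Omega$ for all large $t$. For such $t$ and all $q,q'\in Q$,
\begin{equation}\label{eq: close}
\varphi(q')=\varphi(q)+\zeta_t\quad\Longrightarrow\quad
|f(g_{-t}q')-f(u_r^-g_{-t}q)|\le\varepsilon.
\end{equation}

By Proposition \ref{prop: ac} we can write
$\tmu|_Q=\int\nu_\zeta\,\theta(\zeta)\,d\zeta$, where
$\theta\in L^1(\R\times W)$ and $\nu_\zeta$ is a probability measure on
$\varphi^{-1}(\zeta)$. Changing variables, we also have
$\tmu|_Q=\int\nu_{\zeta+\zeta_t}\,\theta(\zeta+\zeta_t)\,d\zeta$. Apply
\eqref{eq: close} on the common part
$\min(\theta(\zeta),\theta(\zeta+\zeta_t))$ of the two densities, and bound $f$
by $\|f\|_\infty$ on the remainder. This gives
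\begin{multline*}
\left|\int_Qf(g_{-t}q')\,d\tmu(q')-\int_Qf(u^-_rg_{-t}q)\,d\tmu(q)\right|\\
\le\varepsilon\,\tmu(Q)+\|f\|_\infty\|\theta(\cdot+\zeta_t)-\theta\|_{L^1}.
\end{multline*}
The last term tends to $0$ as $t\to\infty$. Applying \eqref{eq: mixing} to $f$
and to $f\circ u_r^-$ and dividing by $\tmu(Q)$, we get
$|\int f\,d\mu-\int f\circ u_r^-\,d\mu|\le\varepsilon$. So every $u^-_r$
preserves $\mu$, and these elements together with $U$ generate $G$.
\end{proof}

\begin{prop}\label{prop: linear}
If $\mu$ is $G$-invariant then $\mu=m_\N$ for an invariant subvariety
$\N\subset\M$.
\end{prop}

\begin{proof}
For $q\in\Hm$ put $V_q\df\R X_q\oplus\R Y_q\oplus W$. By a {\em leaf} we mean a
connected component of a level set of $q\mapsto V_q$. The leaf through $q$ is a
linear manifold modeled on $V_q$. The leaves partition $\Hm$, and $\Gamma$
permutes them because it fixes $W$.

\textbf{Step 1.} We show that some leaf has positive measure. Conjugating the
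action of $U\times W$ by a quarter turn shows that
$(r,w)\mapsto\Rel_{(0,w)}u_r^-$ is a $\tmu$-preserving action of $\R\times W$ on
the conull set of surfaces without vertical saddle connections. This action does
not change $V_q$. By Lebesgue's density theorem on each orbit and Fubini's
theorem, for $\tmu$-a.e.\ $q\in Q$ the origin is a density point of
$\{(r,w):\Rel_{(0,w)}u_r^-q\in Q\}$. On this set, \eqref{eq: coordinates} gives
\[
\varphi(\Rel_{(0,w)}u_r^-q)=\varphi(q)+
\frac{(\lambda^{-1}r,\ rP\xi+w)}{\lambda(1+r\beta)},
\]
and the right-hand side is a local diffeomorphism at $(r,w)=0$. Put
$Q(T)\df\{q\in Q:V_q=T\}$. We have shown that almost every point of $Q$ lies in
a set $Q(T)$ with $\Leb(\varphi(Q(T)))>0$.

There are only countably many such $T$. To see this, suppose that $(\alpha,w)$
belongs to both $\varphi(Q(T))$ and $\varphi(Q(T'))$. By Corollary
\ref{cor: graph} all of its preimages have the same coordinate $\eta$, so
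$Y_0+\alpha X_0+\eta\in T\cap T'$. Two such vectors with different values of
$\alpha$ would, together with $W$, span both $T$ and $T'$. So for $T\ne T'$ the
set $\varphi(Q(T))\cap\varphi(Q(T'))$ lies in a hyperplane
$\{\alpha=\mathrm{const}\}$, which is Lebesgue null. This proves countability.
Since each level set has countably many components, some leaf $\LL'$ which meets
$Q$ satisfies $\tmu(\LL')>0$. Note that $\LL'\subset\LL$.

\textbf{Step 2.} We identify $\tmu$ on $\LL'$. If a leaf is modeled on $T$, the
unimodular group $H\df G\ltimes W^2$ acts simply transitively on the area-one
locus of $T^2$. A fixed Haar measure $m_H$ thus induces, via $\dev$, a measure
$\vol$ on each leaf, and $\Gamma$ respects these measures. Since $H$ preserves
both the area and Lebesgue measure on $T^2$, $\vol$ is proportional to the
measure given by the cone construction.

The one-parameter subgroups of $G$, and the local flows $\Rel_{(\tau w,0)}$ and
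$\Rel_{(0,\tau w)}$ for $w\in W$, preserve both $\tmu|_{\LL'}$ and $\vol$. Their
generators span the tangent spaces of the connected manifold $\LL'$. So the
density of $\tmu|_{\LL'}$ with respect to $\vol$, in the sense of distributions,
has zero derivative. Hence there is a constant $\kappa>0$ such that
$\tmu=\kappa\,\vol$ on $\LL'$, and thus on every $\Gamma$-translate of $\LL'$.

\textbf{Step 3.} We show that $\N\df\pi(\LL')$ is an invariant subvariety. Given
a compact $K\subset\Hm$, choose a compact neighborhood $\Omega$ of the identity
in $H$ such that $\Omega\cdot K$ is defined. A translate of $\LL'$ which
contains a point $p\in K$ also contains $\Omega\cdot p$, and this set has
measure $\kappa\,m_H(\Omega)$. Distinct translates are disjoint and
$\tmu(\Omega\cdot K)<\infty$, so only finitely many translates meet $K$. If
$\LL'$ is modeled on $T$, its stabilizer acts trivially on $W$ and preserves the
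intersection form on the plane $T/W$, so it acts on $T$ with determinant one.

Thus $\N\subset\M$ is an invariant subvariety. It has positive measure, so
$\mu(\N)=1$ by ergodicity, and $\mu=m_\N$ by Step 2.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm: main}
Let $\M$ be an invariant subvariety of rank one and of any Rel-dimension. Every
saddle connection free ergodic $U$-invariant probability measure $\mu$ on $\M$
has the form $\Rel_{x*}m_\N$, where $\N\subset\M$ is an invariant subvariety and
$x\in Z_\M$.
\end{thm}

\begin{proof}
Take $z$ from Corollary \ref{cor: A}. The measure $\mu'\df\Rel_{z*}\mu$ is
$A$-invariant. By Proposition \ref{prop: real rel} it is again a saddle
connection free ergodic $U$-invariant probability measure on $\M$, so everything
in this section applies to it. Propositions \ref{prop: G} and
\ref{prop: linear} give $\mu'=m_\N$, and we take $x=-z$.
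\end{proof}

\begin{remark}
It is pointed out in \cite[Rem.~3.4]{CWY} that an induction on the dimension of
the stabilizer of $\mu$ would require a drift argument along larger groups, and
with it a group law for Rel which fails in general. We avoid this difficulty
because we only drift along $U$. The invariance under $W$ enters through the
count in Proposition \ref{prop: ac} and through Proposition \ref{prop: linear},
and both need only small Rel deformations.
\end{remark}

\section{Marked points and equidistribution}

The rank of an invariant subvariety is determined by the absolute periods of its
surfaces, and these do not change when marked points are forgotten. Theorem
\ref{thm: main} therefore includes the following statement, which contains
\cite[Cor.~4.5]{CWY}.

\begin{cor}
If forgetting marked points maps the invariant subvariety $\M$ to an invariant
subvariety of rank one, then $\M$ satisfies the weak classification of
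$U$-invariant measures.
\end{cor}

\begin{remark}
The weak classification is a hypothesis in the results of
\cite[\S\S6--7]{CWY} on genericity of orbits, uniform equidistribution, limits
of pushed measures and of circle averages, and quadratic growth of saddle
connections. We have not revisited those deductions. By Theorem \ref{thm: main},
their hypothesis holds in every invariant subvariety of rank one.
\end{remark}

\end{document}
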